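\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{sectsty}
\sectionfont{\centering}
\usepackage[linktocpage,colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vir}{\mathrm{vir}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
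\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fN}{\mathfrak{N}}

\title{\textbf{SEVERAL PUNCTURES AND INTEGRALITY FOR THE GROSS-SIEBERT INTRINSIC MIRROR RING}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Y.~Wang expressed the structure constants of the Gross-Siebert mirror ring of a smooth log Calabi-Yau pair $(W,D)$ through the 2-point relative invariants $N_{a,b}$. We extend this formula from one puncture to any number of punctures, and prove that each of its terms is an integer. The denominators of $N_{a,b}$ are governed by a multiple cover formula, and no positivity of $D$ is needed. We also prove that the structure constants are integers for every simple normal crossings pair with $K_W+D$ nef or anti-nef, and in particular whenever $K_W+D\equiv0$. This settles, for these pairs, a question left open by Gross and Siebert. We close with examples for $\PP^2$ and a smooth cubic.
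\end{abstract}

\tableofcontents

\section{Introduction}

Let $(W,D)$ be a simple normal crossings pair with $K_W+D$ nef or anti-nef. Gross and Siebert \cite{GS} construct a ring $R(W,D)$ with a basis $\vartheta_p$ indexed by contact orders, and with product
\[
\vartheta_p\cdot\vartheta_q=\sum_{\beta,r}N^\beta_{pqr}\,t^\beta\vartheta_r .
\]
The rational number $N^\beta_{pqr}$ is a virtual count of genus zero punctured maps \cite{ACGS} of class $\beta$ and contact orders $p,q,-r$, with a point constraint at the last marking.

Suppose now that $(W,D)$ is a \emph{smooth log Calabi-Yau pair}, meaning that $W$ is smooth and projective and $D$ is a smooth connected anticanonical divisor. Write $N^\beta_{a,b}$ for the genus zero relative invariant with contact orders $a,b$ and a point constraint at the second marking. It is zero unless $a,b>0$ and $a+b=D\cdot\beta$. Wang \cite[Theorem 1.1]{Wa} proved that, for $\beta\ne0$ and $r>0$,
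\begin{equation}\label{eq:wang}
N^\beta_{pqr}=(q-r)N^\beta_{p,q-r}+(p-r)N^\beta_{q,p-r}.
\end{equation}
You \cite{Y1} independently found this identity for the invariants of \cite{FWY}, and computed $\vartheta_1$ by mirror maps in \cite{Y1,Y2}. Johnston \cite{J2} has since obtained a product formula of this kind for general log Calabi-Yau pairs, in terms of broken line invariants.

We improve \eqref{eq:wang} in two respects. It treats only one puncture, and it is only an identity of rational numbers. Denominators do occur: for $\PP^2$ and a cubic, $N_{2,4}=7/2$.

For $m\ge1$ and positive integers $p,q,r_1,\dots,r_m$, let $N^\beta_{p,q;r_1,\dots,r_m}$ be the genus zero punctured invariant with contact orders $p,q,-r_1,\dots,-r_m$ and a point constraint at the first puncture. It is defined by the refined virtual class of \cite{BNR}, and the virtual dimension is zero for every $m$. Put $r_I=\sum_{i\in I}r_i$.

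\begin{theorem}\label{thm:A}
For every smooth log Calabi-Yau pair and every $\beta\neq0$,
\[
N^\beta_{p,q;r_1,\dots,r_m}=\sum_{\substack{I\sqcup J=\{1,\dots,m\}\\ 1\in J}}
(p-r_I)^{|I|}(q-r_J)^{|J|}\,N^\beta_{p-r_I,\,q-r_J}\ +\ (p\leftrightarrow q).
\]
Every summand on the right is an integer.
\end{theorem}

The case $m=1$ of the identity is \eqref{eq:wang}. Theorem \ref{thm:general} allows any number of ordinary markings with arbitrary even insertions. When $\dim W\le3$ it allows arbitrary even insertions at the punctures too. The integrality comes from the following sharper statement, in which $N^{\beta/k}$ and $n^{\beta/k}$ denote sums over all classes $\beta'$ with $k\beta'=\beta$.

\begin{theorem}\label{thm:B}
For every smooth log Calabi-Yau pair there are integers $n^\beta_{a,b}$ such that
\[
N^\beta_{a,b}=\sum_{k\mid\gcd(a,b)}\frac1k\,n^{\beta/k}_{a/k,\,b/k}.
\]
In particular $\gcd(a,b)\,N^\beta_{a,b}\in\ZZ$.
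\end{theorem}

The denominator $\gcd(a,b)$ is attained infinitely often, see \S\ref{sec:P2}. For the structure constants themselves, smoothness of $D$ can be dropped.

\begin{theorem}\label{thm:C}
Let $(W,D)$ be a simple normal crossings pair as in \cite{GS}, with $W$ projective, or projective and log smooth over an affine curve. If $K_W+D$ is nef or anti-nef, then all $N^\beta_{pqr}$ are integers. Hence $R(W,D)$ with its theta basis is defined over $\ZZ$.
\end{theorem}

\begin{remark}
Gross and Siebert point out in the introduction of \cite{GS} that their structure constants can be negative, and that integrality is not known in general. It was known in cases where the constants are naive counts of curves, notably for classes of affine $W\setminus D$ with maximal boundary \cite{KY,J1}. Theorem \ref{thm:C} needs neither affineness nor maximality. We do not treat the second setting of \cite{GS}, where $K_W+D$ is only assumed to be effective and supported on $D$.
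\end{remark}

\begin{remark}
The identity in Theorem \ref{thm:A} rests on a recursion modelled on Gathmann's \cite{Ga}. For one puncture this recursion is \cite[Example 5.5]{FWY}. You \cite{Y1} proved cases of Theorem \ref{thm:general} in which all punctures carry the unit class and all ordinary markings but one have contact order $1$.

For integrality we compare each invariant with a holomorphic Euler characteristic by Kawasaki's formula. This idea comes from quantum $K$-theory, see Givental-Tonita \cite{GT} and Chou-Lee \cite{CL}. The new step is the control of twisted sectors for logarithmic and punctured maps. These sectors can have positive virtual dimension, and we show that their virtual classes vanish by bounding the dimension of the family of quotient maps.
\end{remark}

\textbf{Notations:} We work over $\mathbb{C}$. All curves have genus zero, Chow groups have rational coefficients, and insertions have even degree. The logarithmic tangent bundle is written $\Theta$, and $\cA=[\mathbb{A}^1/\Gm]$.

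\section{Preliminaries and review}

\subsection{An unobstructed ambient target}\label{ss:ambient}
Let $W$ be smooth and projective over an affine variety, with a simple normal crossings divisor $D=D_1+\dots+D_s$. Write each $\cO(D_j)$ as a difference of very ample bundles. This gives a closed embedding of $W$ in a product $\PP$ of projective spaces and an affine space, and line bundles $L_j$ on $\PP$ extending $\cO(D_j)$. We omit the affine factor if $W$ is projective. Put $c(\beta)=c_1(T_\PP)\cdot\beta$.

Let $Y$ be the total space of $\bigoplus L_j$, with the log structure of its $s$ coordinate divisors. The equations of the $D_j$ give a strict closed embedding $W\subset Y$. Its normal bundle $\cN$ fits into
\begin{equation}\label{eq:normal}
0\to\Theta_W\to\Theta_Y|_W\to\cN\to0 .
\end{equation}
The bundle $\Theta_Y$ is an extension of $T_\PP$ by a trivial bundle. So $H^1(C,f^*\Theta_Y(-x))=0$ for every genus zero map $f$ and smooth point $x$, and the same holds for $\cN$.

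Fix $z\in W$, and denote its image in $\PP$ also by $z$. Let $K_n(Y,z)$ be the stack of $n$-pointed stable maps sending the last marking $x_\out$ to $z$. For a family $\cV\to K_n(Y,z)$, let $\cV_W\subset\cV$ be the closed substack where the map factors through $W$, with ideal $\mathcal I$. On $\cV_W$ we have the vector bundle
\begin{equation}\label{eq:rank}
E=\pi_*f^*\cN(-x_\out),\qquad \operatorname{rk}E=c(\beta)+(K_W+D)\cdot\beta .
\end{equation}
Pulling back the equations of $W$ gives a map $f^*\cN^\vee\to\pi^*(\mathcal I/\mathcal I^2)(-x_\out)$, and hence a surjection
\begin{equation}\label{eq:conormal}
E^\vee\to\mathcal I/\mathcal I^2 .
\end{equation}
This embeds the normal cone of $\cV_W$ in $E$. We write $\iota^![\cV]$ for its intersection with the zero section. The operation $\iota^!$ is the virtual pullback \cite{Ma} for the standard relative obstruction theory of $K_n(W,z)\subset K_n(Y,z)$, and it commutes with proper pushforward. Without a point constraint we use the same notation, with $E=\pi_*f^*\cN$.

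\subsection{Punctured maps and refined classes}\label{ss:refined}
Let $\fN$ be the stack of basic prestable $n$-pointed log maps to $\cA^s$ with all contact orders zero. It is log \'etale over the stack of prestable curves \cite{AW}, so it is log smooth of dimension $n-3$. Its universal map consists of line bundles with sections $(\cL^0_j,\sigma_j)$. Let $\fD_{ij}\subset\fN$ be the zero divisor of $x_i^*\sigma_j$.

Given contact orders $\mu_i\in\ZZ^s$, put $\cL_j=\cL_j^0(\sum_i\mu_{ij}x_i)$. This twist identifies the stack of basic prestable punctured maps to $\cA^s$ with the closed substack $\bigcap_{\mu_{ij}<0}\fD_{ij}$ of $\fN$, see \cite{ACGS,BNR}. The Artin fan of $W$ is strict and \'etale over $\cA^s$, so we may use $\cA^s$ in its place.

Let $\cB_\mu$ parametrize objects of $\fN$ together with a stable map $f:C\to\PP$ of class $\beta$ and isomorphisms $\cL_j\cong f^*L_j$. It is smooth over $\fN$, hence log smooth. As for ordinary stable log maps \cite{Ch,AC}, forgetting the log structure and keeping $(f,\sigma_1,\dots,\sigma_s)$ is a finite representable morphism. In particular $\cB_\mu$ is affine over $\overline M_{0,n}(\PP,\beta)$. The locus $\bigcap_{\mu_{ij}<0}\fD_{ij}$ in $\cB_\mu$ is the moduli space of stable punctured maps to $Y$. Since $W\subset Y$ is strict, punctured maps to $W$ are those whose underlying map factors through $W$.

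Suppose that $s=1$ and $W$ is projective, and drop the index $j$. The refined class of \cite{BNR} is the virtual pullback of $\prod_{\mu_i<0}\fD_i\cdot[\fN]$ to the space $\sM_\mu(W,\beta)$ of punctured maps. By \eqref{eq:normal} and functoriality of virtual pullbacks \cite[Theorem 4.8]{Ma}, it is the class $\beta$ part of
\begin{equation}\label{eq:refined}
\iota^!\Big(\prod_{\mu_i<0}\fD_i\cdot[\cB_\mu]\Big).
\end{equation}
The line bundle $\cO(\fD_i)$ has class $\ev_i^*c_1(L)+\mu_i\psi_i$. For $\mu_i\neq0$ and $\gamma_i\in H^*(D)$, we write $\langle\prod_i[\gamma_i]_{\mu_i}\rangle_\beta$ for the integral of $\prod\ev_i^*\gamma_i$ against \eqref{eq:refined}. Thus
\[
N^\beta_{a,b}=\langle[1]_a[\pt]_b\rangle_\beta,\qquad
N^\beta_{p,q;r_1,\dots,r_m}=\langle[1]_p[1]_q[\pt]_{-r_1}[1]_{-r_2}\cdots[1]_{-r_m}\rangle_\beta .
\]
Without punctures these are the usual relative invariants \cite{AMW}.

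\subsection{Point-constrained moduli spaces}\label{ss:point}
Let $s$ be arbitrary and $\mu=(p,q,-r)$, and let $z$ lie in the open stratum determined by $r$. We recall the definition of $N^\beta_{pqr}$ from \cite[\S3]{GS}.

The evaluation space $\mathscr P(\cA^s,r)$ parametrizes a line bundle $T$ and line bundles with sections $(M_j,a_j)$, where $a_j=0$ if $r_j>0$. Its log structure is given by the pairs $(M_j\otimes T^{r_j},a_j)$. A punctured map evaluates to this space, with $T$ the tangent line at $x_\out$. The point constraint is the fine and saturated base change along a morphism $B\Gm^\dagger\to\mathscr P(\cA^s,r)$ which is $r$ on ghost sheaves. Here $B\Gm^\dagger$ is the closed point of $\cA$. The proper stack $\sM(W,\beta,z)$ has the obstruction theory $R\pi_*f^*\Theta_W(-x_\out)$ over this base change. The number $N^\beta_{pqr}$ is the degree of its virtual class if $(K_W+D)\cdot\beta=0$, and is zero otherwise.

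We exhibit the base change as a Cartier divisor. Form the fine and saturated product
\[
\fN^z=\fN\times_{\cA^s\times B\Gm}\cA .
\]
The first map is $\big(x_\out^*(\cL_j^0,\sigma_j)_j,T\big)$, and the second is $(T,\delta)\mapsto\big((T^{r_j},\delta^{r_j})_j,T\big)$. The stack $\fN^z$ is a $\Gm$-torsor over $\fN\times_{\cA^s}\cA$, so it is log smooth of dimension $1$. It carries a section $\delta$ of $T$ and trivializations of the $x_\out^*\cL_j$.

The pairs $(M_j\otimes T^{r_j},a_j)$ and $T$ embed $\mathscr P(\cA^s,r)$ strictly in $\cA^s\times B\Gm$. Its preimage in $\fN$ is the stack of punctured maps. The point constraint is the restriction of our second map to $B\Gm^\dagger$. Therefore the base change of \cite{GS} is the divisor $\{\delta=0\}\subset\fN^z$.

Lifting the constraint to $W$ amounts to choosing non-zero vectors $z_j\in L_j|_z$, where $z_j$ is the $j$-th coordinate of $z\in Y$ if $r_j=0$. Let $\cB$ parametrize objects of $\fN^z$ together with a map $f\in K_3(\PP,z)$ of class $\beta$ and isomorphisms $\cL_j\cong f^*L_j$ taking the trivializations to the $z_j$. Then $\cB$ is log smooth of dimension $c(\beta)+1$ and affine over $K_3(\PP,z)$. Its Cartier divisor $\cD=\{\delta=0\}$ is $\sM(Y,\beta,z)$. As in \S\ref{ss:refined}, the stack $\sM(W,\beta,z)$ is open and closed in $\cD_W$, and its virtual class is the restriction of $\iota^![\cD]$.

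\subsection{The virtual Kawasaki formula}
\begin{theorem}[\cite{To}; see also \cite{RS}]\label{thm:K}
Let $\sM$ be a Deligne-Mumford stack with a perfect obstruction theory. Suppose it has a closed embedding in a smooth proper Deligne-Mumford quotient stack with projective coarse space. Then
\[
\chi(\sM,\cO^\vir)=\sum_{\sZ}\int_{[\sZ]^\vir}
\frac{\operatorname{td}(T^\vir_\sZ)}{\operatorname{ch}\big(\operatorname{Tr}\Lambda_{-1}(N^{\vir}_\sZ)^\vee\big)} .
\]
The sum is over the connected components of the inertia stack $I\sM$. Each carries the invariant part of the obstruction theory, and $N^\vir_\sZ$ is the moving part. The operator $\operatorname{Tr}$ multiplies each eigenbundle by its eigenvalue.
\end{theorem}

The left side is an integer. In virtual dimension zero, the identity sector contributes $\deg[\sM]^\vir$.

\section{The gluing formula for several punctures}

In this section $(W,D)$ is a smooth log Calabi-Yau pair and all contact orders are non-zero.

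\subsection{Splitting at a puncture}
Suppose that $x_0$ is a puncture. A \emph{star} $\Gamma$ is a tree in which a central vertex is joined to every other vertex by an edge $e$ of weight $w_e>0$. There may be no edges. The central vertex carries a class $\beta_0$ and a set of markings $S_0\ni0$. The outer vertex of $e$ carries a class $\beta_e$ and a set $S_e$. These data partition $\beta$ and the markings. We require that vertices of class $0$ have at least three special points, and that $w_e+\sum_{i\in S_e}\mu_i=D\cdot\beta_e$.

Define $\eta_e\in H^*(D)$ by
\[
\int_D\eta_e\,\gamma=\Big\langle[\gamma]_{w_e}\prod_{i\in S_e}[\gamma_i]_{\mu_i}\Big\rangle_{\beta_e}\quad\text{for all }\gamma .
\]
Put $\gamma_i'=\gamma_i$ if $\mu_i>0$, and $\gamma_i'=(D+\mu_i\psi)\gamma_i$ if $\mu_i<0$. Let $\langle\cdots\rangle^D$ denote the absolute invariants of $D$.

\begin{proposition}\label{prop:rec}
We have
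\[
\Big\langle\prod_i[\gamma_i]_{\mu_i}\Big\rangle_\beta
=\sum_\Gamma\frac{\prod_ew_e}{|\Aut\Gamma|}
\Big\langle\gamma_0\prod_{i\in S_0\setminus0}\gamma_i'\prod_e\eta_e\Big\rangle^D_{\beta_0}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1:} Since $\cB_\mu$ is log smooth, the basic monoid has rank one at each generic point of $\fD_0$. In a tropical map to $\mathbb{R}_{\ge0}$, every edge of slope zero has a free length. Every maximal set of vertices of positive height connected by such edges has a free height. The vertex of $x_0$ has positive height, so in rank one it is the only such vertex and no edge has slope zero. Thus the type is a star. The least integral height of its centre is $\lambda=\operatorname{lcm}(w_e)$, and this is the multiplicity of $\fD_0$.

\textbf{Step 2:} A general underlying map of type $\Gamma$ has $\prod w_e/\lambda$ log enhancements, as in \cite[(1.4)]{KLR}. Indeed, fix the rational section of $f^*L$ on the central component with the prescribed zeros and poles. The smoothing parameter of the node $e$ is then determined up to a $w_e$-th root of unity. The remaining automorphisms of the base log point form a group of order $\lambda$, which acts freely on these choices.

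Let $\mathcal S$ be the stack of stable maps $f$ to $\PP$ with a section of $f^*L(\sum_{\mu_i<0}|\mu_i|x_i)$. Let $\rho:\cB_\mu\to\mathcal S$ be the finite forgetful map. We obtain an equality of cycles
\begin{equation}\label{eq:cycle}
\rho_*(\fD_0\cdot[\cB_\mu])=\sum_\Gamma\frac{\prod w_e}{|\Aut\Gamma|}\,
\mathrm{gl}_*\Big[\overline M_{0,S_0\sqcup\{e\}}(\PP,\beta_0)\times_{\prod_e\PP}\prod_e\cB_{(w_e,\,\mu|_{S_e})}\Big].
\end{equation}
Here the classes are taken in $\PP$, and the glued section is zero on the central curve. By homogeneity, each outer factor is a locally trivial fibration over $\PP$. So the fibre products have the expected dimension and are generically reduced, with generic type $\Gamma$.

\textbf{Step 3:} For another puncture $x_i$, the divisor $\fD_i$ is the pullback of the pseudo-divisor on $\mathcal S$ defined by the leading polar coefficient. Intersect \eqref{eq:cycle} with all of these, inside the image of $\rho$. If $i\in S_0$, the coefficient vanishes identically and we get the factor $\ev_i^*c_1(L)+\mu_i\psi_i$. If $i\in S_e$, we get the divisor $\fD_i$ of the outer factor. The resulting classes are supported on stable maps to $Y$, and we apply $\iota^!$.

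The subvariety $W$ meets the zero section $\PP\subset Y$ transversally in $D$. So $\cN|_D$ is the normal bundle of $D$ in $\PP$, and on the central factor $\iota^!$ gives the virtual class of stable maps to $D$. The normalization sequence
\[
0\to E\to\bigoplus_vE_v\to\bigoplus_e\ev_e^*\cN\to0
\]
shows, as in the splitting axiom \cite{Be}, that $\iota^!$ turns gluing along the diagonal of $\PP$ into gluing along the diagonal of $D$. Now use \eqref{eq:refined} and integrate.
\end{proof}

\subsection{Removing punctures}
Let $\mathfrak a\subset H^{\mathrm{even}}(D)$ be the ideal of classes $\varepsilon$ such that $\ev^*\varepsilon\cap[\overline M_{0,1}(D,\beta_0)]^\vir=0$ for all $\beta_0\ne0$. By pullback along the forgetful maps, an invariant of $D$ of non-zero degree vanishes if it has an insertion from $\mathfrak a$.

Since $K_D=0$, the space $\overline M_{0,1}(D,\beta_0)$ has virtual dimension $\dim D-2$, so $[\pt]\in\mathfrak a$. If $\dim W\le3$, then $\overline M_{0,0}(D,\beta_0)$ has negative virtual dimension, so $\mathfrak a$ contains every even class.

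\begin{lemma}\label{lem:string}
Let $\beta\neq0$, $r>0$ and $\varepsilon\in\QQ\cdot1+\mathfrak a$. Let $G_i$ be obtained from $\langle\prod_{j\ge1}[\gamma_j]_{\mu_j}\rangle_\beta$ by replacing $[\gamma_i]_{\mu_i}$ with $[\varepsilon\gamma_i]_{\mu_i-r}$. Then
\[
\Big\langle[\varepsilon]_{-r}\prod_{j\ge1}[\gamma_j]_{\mu_j}\Big\rangle_\beta
=\sum_{\mu_i>r}(\mu_i-r)\,G_i+\sum_{\mu_i<0}\mu_i\,G_i .
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:rec} at the puncture $x_0$ carrying $\varepsilon$. First consider the stars whose centre has class $0$ and exactly three special points. Since $\beta\ne0$, one of these points is an edge. The contact orders at the centre sum to zero, so the third point is a marking $i$ with $\mu_i-r=w_e>0$. These stars give the first sum.

For the other stars the centre stays stable when $x_0$ is forgotten. If $\varepsilon=1$, the string equation of $D$ removes $x_0$. It leaves a sum over the punctures $i\in S_0\setminus0$, with $(D+\mu_i\psi)\gamma_i$ replaced by $\mu_i\varepsilon\gamma_i$. The same holds for $\varepsilon\in\mathfrak a$: both expressions vanish unless $\beta_0=0$, and in that case $\varepsilon$ can be moved to any marking. For fixed $i$, the resulting sum over stars is $\mu_i$ times the expansion of $G_i$ at the puncture $x_i$ given by Proposition \ref{prop:rec}.
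\end{proof}

\begin{theorem}\label{thm:general}
Let $\beta\ne0$, let $p_i,r_j>0$, and let $\varepsilon_j\in\QQ\cdot1+\mathfrak a$. Put $\varepsilon_I=\prod_{j\in I}\varepsilon_j$. Then
\[
\Big\langle\prod_{i=1}^n[\gamma_i]_{p_i}\prod_{j=1}^m[\varepsilon_j]_{-r_j}\Big\rangle_\beta
=\sum\ \prod_{i=1}^n(p_i-r_{I_i})^{|I_i|}\,
\Big\langle\prod_{i=1}^n[\varepsilon_{I_i}\gamma_i]_{p_i-r_{I_i}}\Big\rangle_\beta ,
\]
where the sum is over decompositions $I_1\sqcup\dots\sqcup I_n=\{1,\dots,m\}$ with $p_i>r_{I_i}$ for all $i$.
\end{theorem}

\begin{proof}
We induct on $m$, the case $m=0$ being trivial. Remove the last puncture by Lemma \ref{lem:string}, and expand each term by the induction hypothesis. Fix a decomposition of $\{1,\dots,m\}$, say with $I_i=I\sqcup\{m\}$, and put $a=p_i-r_{I_i}$. This decomposition arises by merging the last puncture into the $i$-th marking, or into a puncture $j\in I$. The $i$-th factor of its coefficient is therefore
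\[
\Big(p_i-r_m-\sum_{j\in I}r_j\Big)a^{|I|}=a^{|I_i|},
\]
and the other factors are as stated.
\end{proof}

Taking $n=2$, $\gamma_1=\gamma_2=1$, $\varepsilon_1=[\pt]$ and $\varepsilon_j=1$ for $j>1$ gives the identity of Theorem \ref{thm:A}. Each summand there is an integer multiple of $aN^\beta_{a,b}$ or $bN^\beta_{a,b}$ for some $a,b$. So its integrality will follow from Theorem \ref{thm:B}.

\section{The integrality theorems}

\subsection{Basic setup}
We treat two settings together.
\begin{enumerate}
\item[(I)] The pair is as in Theorem \ref{thm:C} and $(K_W+D)\cdot\beta=0$. The stacks $\cD\subset\cB$ are those of \S\ref{ss:point}, and $\sM=\sM(W,\beta,z)$.
\item[(II)] The pair is smooth log Calabi-Yau and $z\in D$. The stack $\cD=\cB$ is the fibre over $z$ of the evaluation $\cB_{(a,b)}\to\PP$ at the second marking $x_\out$. It is log smooth of dimension $c(\beta)$. The stack $\sM$ is the class $\beta$ part of $\cD_W$.
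\end{enumerate}
The degree of $\iota^![\cD]$ on $\sM$ is $N^\beta_{pqr}$ in (I). It is $N^\beta_{a,b}$ in (II), because $\cN|_D$ is the normal bundle of $D$ in $\PP$. In both settings:
\begin{equation}\label{eq:zero}
K_W+D\text{ has degree zero on every component of every curve in }\sM.
\end{equation}

Choose a projective resolution $\widetilde\cB\to\cB$ which is an isomorphism over the smooth locus. Let $\widetilde\cD$ and $\widetilde\sM$ be the preimages of $\cD$ and $\sM$. The stack $\widetilde\cD$ is a local complete intersection, so the relative obstruction theory gives $\widetilde\sM$ an absolute one, with virtual class $\iota^![\widetilde\cD]$. The cycle $[\widetilde\cD]$ pushes forward to $[\cD]$, so the degree is unchanged.

The stack $\sM$ is proper and affine over $K_n(\PP,z)$, hence finite over it. Thus $\widetilde\sM$ embeds in a projective bundle over $K_n(\PP,z)$, and Theorem \ref{thm:K} applies. Moreover $\widetilde\cB$ is representable over $K_n(\PP,z)$. So a non-trivial automorphism $g$ of a point of $\widetilde\cB$ acts non-trivially on the curve.

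The components $\cZ$ of the inertia stack $I\widetilde\cB$ are smooth. We write $\sZ=\cZ\times_{\widetilde\cB}\widetilde\sM$, so that $I\widetilde\sM$ is the disjoint union of the $\sZ$. Let $\cV\subset\cZ$ be an integral closed substack lying over $\widetilde\cD$. The normal cone of $\cV_W$ in $\cV$ lies in the invariant subbundle $E^g$. We write $\iota_g^![\cV]$ for its intersection with the zero section of $E^g$, restricted to $\sZ$.

Taking invariants in the triangle which relates the obstruction theories of $\widetilde\sM$ and $\widetilde\cD$, and applying \cite[Theorem 4.8]{Ma}, gives
\begin{equation}\label{eq:sector}
[\sZ]^\vir=\begin{cases}
\iota_g^!(\widetilde\cD\cdot[\cZ])&\text{in (I), if $g$ acts trivially on $T$},\\
\iota_g^![\cZ]&\text{otherwise.}
\end{cases}
\end{equation}
Note that in (I) the section $\delta$ vanishes on $\cZ$ if $g$ acts non-trivially on $T$.

\subsection{Quotients of logarithmic maps}
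Let $\cV$ be as above, with universal curve $C$. Let $C'$ be either $C$ itself, or the side containing $x_\out$ of a $g$-fixed nodal section, with that node marked. Let $n\ge2$ be the number of markings of $C'$.

We root the dual tree at the vertex $v_\out$ carrying $x_\out$. No power of $g$ exchanges the branches of a node, since it preserves the root. So $C'/\langle g\rangle$ is a family of prestable curves, and the map to $Y$ descends to it. Stabilizing gives
\[
\kappa:\cV\to K_n(Y,z).
\]
Let $\bar\beta$ be the class in $\PP$ of these quotient maps.

The stabilization is easy to describe. The root component has two fixed special points, so it stays stable. Any other component has one special point leading to the root. Its quotient is unstable only if it is contracted and the remaining special points form a single orbit, necessarily of nodes. Hence only contracted components with exactly two nodes and no markings are removed. We call these \emph{bridges}. In particular, if $C'$ is reducible then so is its stabilized quotient.

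At a point of $\cV$, let $Q$ be the stalk of the ghost sheaf of $\cB$. The tropical map has heights $h(v)\in Q^s$, lengths $\ell_e\in Q\setminus0$ and slopes $u_e\in\ZZ^s$. For an edge $e$ from $v$ to $v'$ we have $h(v')-h(v)=\ell_eu_e$. In (I), the section $\delta$ defines $\bar\delta\in Q$ with $h(v_\out)=\bar\delta\,r$, and $\bar\delta\ne0$ because $\cV$ lies over $\cD$. In (II), we put $\bar\delta=h(v_\out)$.

The next proof describes log maps by rational sections, in the manner of \cite{FT}.

\begin{lemma}\label{lem:dim}
Consider a general point of $\cV$.
\begin{enumerate}
\item[(a)] If $\bar\delta\neq0$ or $C'$ is reducible, then $\dim\kappa(\cV)\le c(\bar\beta)+n-3$.
\item[(b)] Suppose that $\bar\delta\ne0$, and that some homomorphism $Q\to\mathbb N$ kills $\bar\delta$ and is positive on the lengths of all nodes in some $g$-orbit of nodes of $C'$. Then $\dim\kappa(\cV)\le c(\bar\beta)+n-4$.
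\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: rational sections.} Take a general closed point and split its log structure as $\mathbb{C}^*\oplus Q$. On a component $C_v$, divide the $j$-th logarithmic coordinate of the map by $h_j(v)$. This gives a non-zero rational section $\phi_{v,j}$ of $f^*L_j$. Its zeros and poles lie at the special points, and their orders are the contact orders. The $j$-th coordinate of $C_v\to Y$ is $\phi_{v,j}$ if $h_j(v)=0$, and is zero otherwise.

Let $\TT=\Gm^s$, and let $Y^\circ\subset Y$ be the complement of the coordinate divisors, a $\TT$-torsor over $\PP$. For $u\in\ZZ^s$, let $\TT_u\subset\TT$ be the image of the cocharacter $u$. View $\phi_v$ as a rational map to $Y^\circ$. At a special point where it has order $u$, it has a limit in $Y^\circ/\TT_u$. These limits satisfy two conditions.
\begin{enumerate}
\item[(i)] At each node $e$, the two limits in $Y^\circ/\TT_{u_e}$ agree.
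\item[(ii)] The limit at $x_\out$ is a fixed point: the class of $(z_j)$ in $Y^\circ/\TT_r$ in (I), and $z\in\PP=Y^\circ/\TT$ in (II).
\end{enumerate}
Condition (ii) is the point constraint. For (i), choose branch coordinates with $xy=\ell_e$ in the log structure, written multiplicatively. The $j$-th logarithmic coordinate is then a unit times $h_j(v)x^{u_{e,j}}=h_j(v')y^{-u_{e,j}}$, and both limits are given by the values of these units at the node.

\textbf{Step 2: descent.} Working outward from the root, choose a subtree of the dual tree of $C'$ which maps isomorphically to the quotient tree. Let $k$ be the order of $g$. A power of $g$ preserving $C_v$ preserves the divisor of $\phi_{v,j}$, so it multiplies $\phi_{v,j}$ by a $k$-th root of unity. Hence $\phi_{v,j}^k$ descends to a rational section $\bar\phi_{v,j}$ of $L_j^k$ on the quotient of $C_v$.

Let $Y_k$ be the total space of $\bigoplus L_j^k$. The $k$-th power map $Y\to Y_k$ is finite, and it induces a quasi-finite map on spaces of stable maps. So it suffices to bound the dimension of the resulting family of maps to $Y_k$.

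The order of $\bar\phi_v$ at a special point is a positive multiple of the order of $\phi_v$ above it. So the subtori $\TT_u$ are unchanged, and (i) and (ii) hold for the $\bar\phi_v$, with $Y_k^\circ$ in place of $Y^\circ$. On a bridge, $\bar\phi_v$ is a constant times a monomial $x^u$. Its orders at the two ends are opposite and its two limits are equal. Therefore (i) and (ii) persist when the bridges are removed.

Now let $v$ be a vertex of the stabilized tree, with parent $v^-$. Let $\TT_v$ be the subtorus attached to the special point of $v$ leading to $x_\out$, and let $u_v$ span its Lie algebra. Then, for a suitable sign of $u_v$,
\begin{equation}\label{eq:heights}
h(v)-h(v^-)=\ell_vu_v ,
\end{equation}
where $\ell_v$ is a positive rational combination of the lengths of the edges between $v^-$ and $v$. For the root, \eqref{eq:heights} holds with $h(v^-)=0$ and $\ell_v=\bar\delta$, taking $u_v=r$ in (I) and $u_v=1$ in (II).

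Let $d$ be the dimension of the span of the $\ell_v$ in $Q^{\mathrm{gp}}\otimes\QQ$. In case (a) we have $d\ge1$. In case (b) our subtree contains an edge of the given orbit. So the given homomorphism is positive on some $\ell_v$ and kills $\bar\delta\neq0$, whence $d\ge2$.

\textbf{Step 3: counting parameters.} Fix the stabilized tree, the classes $\bar\beta_v$, the orders at special points, and the set of pairs $(v,j)$ with $h_j(v)=0$. Let $n_v$ be the number of special points of $v$.

The choices of a map to $\PP$ and of $\bar\phi_v$ form a $\TT$-torsor over $M_{0,n_v}(\PP,\bar\beta_v)$, of dimension $\dim Y+c(\bar\beta_v)+n_v-3$. The limit map to $Y_k^\circ/\TT_v$ is smooth. So imposing (ii) at the root, and (i) at each later vertex, leaves $c(\bar\beta_v)+n_v-3+\dim\TT_v$ parameters at $v$. If there are $V$ vertices, then $\sum(n_v-3)=n-2-V$. The total number of parameters is therefore
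\[
c(\bar\beta)+n-2-\nu,\qquad \nu=\#\{v:u_v=0\}.
\]

A homomorphism $\lambda:Q^{\mathrm{gp}}\to\ZZ$ gives a one-parameter group which rescales each $\bar\phi_v$ by the cocharacter $\lambda(h(v))$. It preserves (i) and (ii), by \eqref{eq:heights}. It does not change the map to $Y_k$, since it fixes $\bar\phi_{v,j}$ whenever $h_j(v)=0$. These groups generate a subtorus of $\TT^V$, which acts freely. By \eqref{eq:heights}, its dimension is that of the span of the $\ell_v$ with $u_v\ne0$, which is at least $d-\nu$.

So for fixed discrete data, including this subtorus, the maps lie in a constructible set of dimension at most $c(\bar\beta)+n-2-d$. There are countably many discrete data and $\mathbb{C}$ is uncountable, so the lemma follows.
\end{proof}

The following vanishing principle is close to the one in the appendix of \cite{GS}. Let $\psi$ be the cotangent class at $x_\out$ on $K_n(Y,z)$.

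\begin{lemma}\label{lem:vanish}
If $l\ge0$ and $\dim\kappa(\cV)<c(\bar\beta)+l$, then $\kappa^*\psi^l\cap\iota^!_g[\cV]=0$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the closure of $\kappa(\cV)$. Let $\bar E$ be the bundle \eqref{eq:rank} on $\mathcal U_W$, and $\bar{\mathfrak C}\subset\bar E$ the normal cone of $\mathcal U_W$ in $\mathcal U$. We keep only the connected components which meet the image of $\cV\cap\sZ$. On these, $\operatorname{rk}\bar E=c(\bar\beta)$ by \eqref{eq:zero}.

Invariant sections of $f^*\cN(-x_\out)$ on $C'$ are the same as sections on the stabilized quotient. Restriction to $C'$ thus gives a map $E^g\to\kappa^*\bar E$. It is surjective by the vanishing of $H^1$ in \S\ref{ss:ambient}. The map \eqref{eq:conormal} is defined by pulling back equations of $W$, so it is compatible with restriction, quotient and stabilization. Hence the normal cone $\mathfrak C\subset E^g$ of $\cV_W$ maps into $\bar{\mathfrak C}$.

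To intersect $\mathfrak C$ with the zero section, we may first intersect it with the kernel of $E^g\to\kappa^*\bar E$. This first operation, multiplied by $\psi^l$, is the pullback of a bivariant class $\alpha$ on $\bar{\mathfrak C}$. Its degree is $c(\bar\beta)+l>\dim\mathcal U=\dim\bar{\mathfrak C}$.

Let $Z$ be an irreducible component of $\mathfrak C$. Choose smooth varieties $Z'$ and $B$, proper and generically finite over $Z$ and over the closure of its image in $\bar{\mathfrak C}$ respectively, with a compatible morphism $Z'\to B$. Then $\alpha\cap[B]=0$, since it has negative dimension. Its Gysin pullback to $Z'$ is $\alpha\cap[Z']$, which pushes forward to a positive multiple of $\alpha\cap[Z]$. So $\alpha\cap[\mathfrak C]=0$.
\end{proof}

\subsection{The structure constants}
\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume $(K_W+D)\cdot\beta=0$, so we are in setting (I). Let $\cZ$ be a component of $I\widetilde\cB$ with $g\ne1$. We show that $[\sZ]^\vir=0$, using \eqref{eq:sector}.

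Each curve has a unique \emph{central} component, on which the paths to the three markings leave through distinct points. The automorphism $g$ fixes these three points, so it acts trivially on this component. Hence every curve over $\cZ$ is reducible.

\textbf{Case 1: $g$ acts non-trivially on $T$.} Then $x_\out$ is not on the central component. At the generic point of $\cZ$, take the first node on the path from $x_\out$ to the central component. It is fixed by $g$ and separates $x_\out$ from both other markings. Since $\cZ$ is normal and the nodal locus is finite over it, this node extends to a section. Let $C'$ be the side containing $x_\out$, so that $n=2$. Lemma \ref{lem:dim}(a) gives $\dim\kappa(\cZ)\le c(\bar\beta)-1$. By Lemma \ref{lem:vanish}, $\iota_g^![\cZ]=0$.

\textbf{Case 2: $g$ acts trivially on $T$, and $\delta$ vanishes on $\cZ$.} Take $C'=C$, so that $n=3$. The component carrying $x_\out$ is fixed pointwise, so $c_1(T)=-\kappa^*\psi$. Thus
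\[
[\sZ]^\vir=-\kappa^*\psi\cap\iota_g^![\cZ].
\]
Lemma \ref{lem:dim}(a) gives $\dim\kappa(\cZ)\le c(\bar\beta)$, and Lemma \ref{lem:vanish} applies with $l=1$.

\textbf{Case 3: $g$ acts trivially on $T$, and $\delta$ is not identically zero on $\cZ$.} Then $\widetilde\cD\cdot[\cZ]$ is a combination of prime divisors $\cV\subset\cZ$. At a point of $\cV$, the nodes which are not smoothed in $\cZ$ form a non-empty $g$-stable set. Consider the generization map from $Q$ to the monoid at the generic point of $\cZ$. It kills $\bar\delta$, and it kills none of the lengths of these nodes. Composing it with a homomorphism to $\mathbb N$ that is positive on non-zero elements, we get the hypothesis of Lemma \ref{lem:dim}(b) with $C'=C$. So $\dim\kappa(\cV)\le c(\bar\beta)-1$, and $\iota_g^![\cV]=0$ by Lemma \ref{lem:vanish}.

Only the identity sector remains in Theorem \ref{thm:K}. Therefore
\[
N^\beta_{pqr}=\chi(\widetilde\sM,\cO^\vir)\in\ZZ .\qedhere
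\]
\end{proof}

\subsection{The 2-point invariants}
\begin{proof}[Proof of Theorem \ref{thm:B}]
We are in setting (II). Put $\chi^\beta_{a,b}=\chi(\widetilde\sM,\cO^\vir)\in\ZZ$. We claim that
\begin{equation}\label{eq:chi}
\chi^\beta_{a,b}=\sum_{k\mid\gcd(a,b)}\frac{\varphi(k)}k\,N^{\beta/k}_{a/k,\,b/k},
\end{equation}
where $\varphi$ is Euler's function.

Let $\cB^\circ\subset\cB$ be the dense open locus where the curve is smooth and does not map into the zero section. It is smooth, so it is also open in $\widetilde\cB$. If the generic point of $\cZ$ does not lie over $\cB^\circ$, then $\bar\delta\ne0$ or $C$ is reducible. In that case $[\sZ]^\vir=0$, by Lemmas \ref{lem:dim}(a) and \ref{lem:vanish} with $n=2$.

Over $\cB^\circ$, the automorphism $g$ is a rotation of $(\PP^1,0,\infty)$ by a root of unity $\zeta$, say of order $k$. The quotient map has contact orders $a/k,b/k$. Conversely, such a map has a unique cyclic cover of degree $k$ totally ramified at the two markings. So the sector of $\zeta$ over $\cB^\circ$ is a $\mu_k$-gerbe over the open part of the stack $\cB'$ defined as $\cB$ was, but with the degree and contact orders divided by $k$.

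Let $\cZ$ be the closure of this sector in $I\widetilde\cB$. It is proper over $K_2(Y,z)$ by its own stable map. A map and its quotient have the same image in $Y$, so $\kappa$ is proper too. Hence $\kappa_*[\cZ]$ is $1/k$ times the pushforward of $[\cB']$.

The degree in $\PP$ drops by the factor $k$ at every point of $\cZ$. So the quotient has degree $k$ over each non-contracted component, and on $\cZ_W$ the classes in $H_2(W,\ZZ)$ also differ by the factor $k$. Since $E^g=\kappa^*\bar E$, we conclude that $[\sZ]^\vir$ has dimension zero and degree $\frac1kN^{\beta/k}_{a/k,b/k}$.

It remains to see that the denominator in Theorem \ref{thm:K} has degree zero part equal to $1$. For this it suffices that each eigenspace of $N^\vir_\sZ$ has virtual rank zero. Fix an eigenvalue $\omega\ne1$.

Over $\cB^\circ$, the tangent space of $\cB$ differs from $H^0(C,f^*\Theta_Y)$ by $T_z\PP$ and by the Lie algebra of $\Aut(\PP^1,0,\infty)$. The automorphism $g$ acts trivially on both. So the $\omega$-eigenbundles of $T\widetilde\cB$ and $\pi_*f^*\Theta_Y$ have equal rank on all of $\cZ$. By \eqref{eq:normal}, the rank in question is then the Euler characteristic of the $\omega$-part of $H^*(C,f^*\Theta_W)$. This is
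\[
\chi\big(C/\langle g\rangle,\ F_\omega\otimes\bar f^*\Theta_W\big),
\]
where $F_\omega$ is the $\omega$-eigensheaf of the direct image of $\cO_C$ and $\bar f$ is the quotient map. By \eqref{eq:zero} and Riemann-Roch, it equals $\dim W\cdot\chi(F_\omega)$. This is zero, because $H^*(C,\cO_C)$ is the trivial representation. Summing over $\zeta$ proves \eqref{eq:chi}.

Finally, let $\mu$ be the M\"obius function and define the integers
\[
n^\beta_{a,b}=\sum_{k\mid\gcd(a,b)}\mu(k)\,\chi^{\beta/k}_{a/k,\,b/k}.
\]
The Dirichlet convolution of $\mu(k)$ with $\varphi(k)/k$ is $\mu(k)/k$, whose inverse is $1/k$. So \eqref{eq:chi} gives the stated formula. This also completes the proof of Theorem \ref{thm:A}.
\end{proof}

\section{Calculations for $(\PP^2,D)$}\label{sec:P2}

Let $D$ be a smooth cubic. The degree is determined by the contact orders, so we omit it. From \cite{Wa} we take
\[
N_{1,2}=1,\quad N_{2,1}=4,\quad N_{1,5}=1,\quad N_{5,1}=25,\quad N_{2,4}=\tfrac72,\quad N_{4,2}=14 .
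\]
Theorem \ref{thm:A} gives, in degrees $1$ and $2$,
\begin{align*}
N_{3,2;1,1}&=2N_{2,1}+N_{2,1}+2N_{1,2}=14,\\
N_{2,6;1,1}&=16N_{2,4}+5N_{1,5}+5N_{5,1}=186 .
\end{align*}

In degree $2$, Theorem \ref{thm:B} reads $N_{2,4}=3+\frac12N_{1,2}$ and $N_{4,2}=12+\frac12N_{2,1}$. For a check in degree $3$, use the expansions $\vartheta_p=x^{-p}+\sum_bbN_{p,b}x^b$ of \cite{GRZ,Y1}, with $t=1$. Here
\[
\vartheta_1=x^{-1}+2x^2+5x^5+32x^8+\cdots,\qquad
\vartheta_3=\vartheta_1^3-6=x^{-3}+27x^3+164x^6+\cdots .
\]
So $N_{3,6}=\frac{82}3=27+\frac13N_{1,2}$, as Theorem \ref{thm:B} predicts.

More generally, let $k>1$ be a power of a prime $\ell$. Since $n_{1,2}=1$, Theorem \ref{thm:B} gives $kN_{k,2k}\equiv1\pmod\ell$. Thus the denominator of $N_{k,2k}$ is exactly $k=\gcd(k,2k)$.

\end{document}
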